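\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Fix}{Fix}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Hp{\overline{H}{}^1_p}
\def\betti{\beta_1^{(2)}}

\title{\bf Vanishing of the first $\ell^2$-Betti number and of the first reduced $\ell^p$-cohomology for groups satisfying a law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated group whose first reduced $\ell^p$-cohomology is non-zero for some $1<p<\infty$. We prove that the quotient of $G$ by a finite normal subgroup satisfies no mixed identity. It follows that this cohomology vanishes for every countable group satisfying a law. In particular, all Burnside groups, of any exponent, have first $\ell^2$-Betti number zero. For non-amenable $G$ we show that independent random walks of length $n$ satisfy, with high probability, no relation shorter than $e^{cn}$. By examples of Osin, such a group need not contain a non-abelian free subgroup.
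\end{abstract}

\section{Introduction}

Let $G$ be a finitely generated group and let $1<p<\infty$. The first reduced $\ell^p$-cohomology $\Hp(G)$ is the space of functions on a Cayley graph of $G$ with $p$-summable gradient, taken modulo the closure of the finitely supported functions (see Definition~\ref{coh}). For $p=2$ it vanishes exactly when the first $\ell^2$-Betti number $\betti(G)$ does. Denote by $F_k$ the free group on $x_1,\dots,x_k$. A \textit{mixed identity} of $G$ is a non-trivial element $w$ of the free product $G\ast F_k$ such that $w(g_1,\dots,g_k)=e$ for all $g_1,\dots,g_k\in G$. A \textit{law} is a mixed identity that belongs to $F_k$. This article answers the question of whether a group satisfying a law, for instance a group of finite exponent, can have $\betti(G)>0$, or more generally $\Hp(G)\neq0$. It cannot, because of the following theorem.

\begin{thm}\label{main}
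Let $G$ be a finitely generated group with $\Hp(G)\neq0$ for some $1<p<\infty$. Then $G$ has a largest finite normal subgroup $K$, and $G/K$ has no mixed identity. More precisely, let $X^1_n,\dots,X^k_n$ be independent simple random walks on a Cayley graph of $G$. For every non-trivial $w\in(G/K)\ast F_k$, the probability that $w(X^1_nK,\dots,X^k_nK)$ is trivial tends to $0$ as $n\to\infty$.
\end{thm}

Non-elementary hyperbolic groups have $\Hp(G)\neq0$ for large $p$ (see Gromov~\cite{Gro93}), and for them the conclusion is known. Indeed, Hull and Osin~\cite{HO} proved that an acylindrically hyperbolic group without non-trivial finite normal subgroups has no mixed identity, and Maher and Sisto~\cite{MS} described the subgroups generated by random walks in such groups. These results rest on the presence of free subgroups. Peterson and Thom~\cite{PT} obtained non-abelian free subgroups from $\betti(G)>0$ when $G$ is torsion-free and no non-zero element of $\Z G$ has a kernel in $\ell^2(G)$. In general there are none, since Osin~\cite{Osin} constructed finitely generated torsion groups with $\betti(G)>0$. Another feature of negative curvature, proper proximality, was recently derived from $\betti(G)>0$ by Osin, Toyosawa and Yang~\cite{OTY}. It does not exclude mixed identities, as the group $F_2\times F_2$ shows.

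From Theorem~\ref{main} we deduce:

\begin{cor}\label{law}
Let $G$ be either a countable group satisfying a law, or a finitely generated group with an infinite normal subgroup satisfying a law. Then $\Hp(G)=0$ for all $1<p<\infty$. In particular $\betti(G)=0$.
\end{cor}

For $p=2$ and amenable $G$, the vanishing is a theorem of Cheeger and Gromov~\cite{CG}. For other values of $p$ it was known for several classes of groups with a law. These include polycyclic groups (Tessera~\cite{Tes}), Liouville groups, and amenable groups when $p\leq2$ (Gournay~\cite{Gou15}); see~\cite[Remark~5.2]{Gou16} for a longer list. The corollary is of most interest for non-amenable groups, where the basic examples are Burnside groups.

\begin{cor}\label{burnside}
Every finitely generated group $G$ of finite exponent has $\betti(G)=0$. On each of its Cayley graphs, the $p$-harmonic functions of finite $p$-energy are constant for all $1<p<\infty$, and the free and wired uniform spanning forests coincide.
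\end{cor}

As far as we know, the question of the $\ell^2$-Betti numbers of free Burnside groups goes back to Gaboriau. The closest earlier result that we are aware of is due to Feldkamp and Kionke~\cite{FK}. They proved that $\betti(G)\leq 2q-2$ if $G$ has prime exponent $q$, and deduced that $\betti$ vanishes for free Burnside groups of sufficiently large prime exponent. Corollary~\ref{burnside} puts no condition on the exponent, does not require the group to be relatively free, and uses none of the structure theory of Burnside groups. Corollary~\ref{law} can also be compared with the theorem of Dru\c{t}u and Sapir~\cite{DS} that a group which satisfies a law and is not virtually cyclic has no cut points in its asymptotic cones.

The proof is quantitative. It shows that the orders of elements in Osin's groups have to be very large.

\begin{cor}\label{girth}
Let $G$ be a finitely generated non-amenable group with $\Hp(G)\neq0$ for some $1<p<\infty$, for example a finitely generated group with $\betti(G)>0$. Fix a Cayley graph of $G$. There is $c>0$ such that for every $k$, with probability tending to $1$, the elements $X^1_n,\dots,X^k_n$ satisfy no non-trivial relation of length at most $e^{cn}$. In particular, if $G$ is a torsion group, then for all large $n$ the ball of radius $n$ contains an element of order greater than $e^{cn}$.
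\end{cor}

Our starting point is the argument by which Stankov~\cite{St} proves that transient random walks on Schreier graphs converge to ends. He bounds the number of points from which a group element $g$ crosses a finite cut by a multiple of $|g|$, and sums this bound against the Green function. We replace the cut by a function with $p$-summable gradient. The number of crossing points is then at most a multiple of $|g|^p$, and we use this count twice. First, it leads to the convergence of the function along the random walk. This step is known (see Gournay~\cite{Gou15}, and Ancona, Lyons and Peres~\cite{ALP} for $p=2$). Second, it gives a ping-pong lemma for paths of length at most $T$, with an exceptional set of size polynomial in $T$ (Lemma~\ref{pingpong}). A random walk avoids sets of polynomial size, so the lemma applies to random elements. This second step is the new one. Its form is modelled on the local-to-global principle for broken geodesics in hyperbolic spaces.

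We obtain nothing about the higher $\ell^2$-Betti numbers of groups satisfying a law, and we do not decide whether infinite such groups have cost $1$.

\section{Preliminaries}

Let $S$ be a finite symmetric generating set of $G$ and let $|\cdot|$ be the word length. For a function $F$ from $G$ to a normed space, put
$$|\nabla F|(x)=\max_{s\in S}\|F(xs)-F(x)\|,$$
and write $\|\nabla F\|_p$ for the $\ell^p$-norm of $|\nabla F|$. Throughout, $1<p<\infty$.

\begin{defi}\label{coh}
Let $D_p(G)$ be the space of functions $f:G\to\R$ with $\|\nabla f\|_p<\infty$. The \emph{first reduced $\ell^p$-cohomology} $\Hp(G)$ is the quotient of $D_p(G)$ by the closure, for the seminorm $\|\nabla f\|_p$, of the space of finitely supported functions.
\end{defi}

This space is isomorphic to the first reduced cohomology of $G$ with coefficients in the regular representation on $\ell^p(G)$, and also to the space of $p$-harmonic functions in $D_p(G)$ modulo constants (see Martin and Valette~\cite{MV}). For a countable group that is not finitely generated we take the former as the definition. Thus $\Hp(G)=0$ means that every cocycle $G\to\ell^p(G)$ is a pointwise limit of coboundaries. The number $\betti(G)$ is the von Neumann dimension of $\overline{H}{}^1_2(G)$ (see~\cite{BV,PT}).

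The next lemma is the $\ell^p$ form of the crossing count in~\cite[Section~3]{St}. It also shows that the finiteness of $\|\nabla F\|_p$ does not depend on $S$.

\begin{lem}\label{count}
For all $g\in G$ we have $\sum_{x\in G}\|F(xg)-F(x)\|^p\leq|g|^p\|\nabla F\|_p^p$. Hence for $\varepsilon>0$,
$$\#\{x\in G:\|F(xg)-F(x)\|>\varepsilon\}\leq\big(|g|\,\|\nabla F\|_p/\varepsilon\big)^p.$$
\end{lem}

\begin{proof}
Write $g=s_1\dots s_r$ with $r=|g|$. Then $\|F(xg)-F(x)\|\leq\sum_{i=0}^{r-1}|\nabla F|(xs_1\dots s_i)$. As a function of $x$, each term has $\ell^p$-norm $\|\nabla F\|_p$.
\end{proof}

Let $\mu$ be the uniform measure on $S$. The simple random walk is $X_n=s_1\dots s_n$, where the increments $s_i$ are independent with distribution $\mu$. We put
$$\rho_n=\max_{x\in G}\P(X_n=x).$$
This sequence is non-increasing. We will use three known facts.

\begin{thm}\label{known}
Let $G$ be a finitely generated group.
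\begin{enumerate}
\item If $G$ is virtually nilpotent, then $\Hp(G)=0$ for all $1<p<\infty$.
\item If $G$ is not virtually nilpotent, then $\rho_n=O(n^{-d})$ for every $d$.
\item If $G$ is non-amenable, then there is $\rho<1$ such that $\rho_n\leq\rho^n$ for all $n$.
\end{enumerate}
\end{thm}

For (1) see~\cite{MV,Tes} or the discussion in~\cite[Section~2.2]{Gou15}. Statement (2) combines Gromov's theorem on polynomial growth~\cite{Gro81,vdDW} with the heat kernel bounds of Varopoulos; see~\cite[Section~14]{Woess}. Statement (3) is due to Kesten~\cite{Kesten}.

We now recall how a function in $D_p(G)$ converges along the walk. The lemma is essentially contained in~\cite{Gou15}. We include a proof, which follows the Green function computation of~\cite{St}.

\begin{lem}\label{conv}
Assume that $G$ is not virtually nilpotent, and let $f\in D_p(G)$.
\begin{enumerate}
\item Almost surely, the limit $Z(x)=\lim_nf(xX_n)$ exists for every $x\in G$.
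\item $\E|Z(x)-f(x)|\to0$ as $x$ leaves every finite set.
\item If the class of $f$ in $\Hp(G)$ is non-zero, then $Z(e)$ is not almost surely constant.
\end{enumerate}
\end{lem}

\begin{proof}
The expected total variation of the sequence $f(xX_n)$ is at most
$$V(x)=\sum_{n\geq0}\sum_{y\in G}\P(X_n=y)\,|\nabla f|(xy).$$
By H\"older's inequality, the $n$-th term is at most $\rho_n^{1/p}\|\nabla f\|_p$. This is summable by Theorem~\ref{known}, which proves (1). Each term tends to $0$ as $x\to\infty$, so $V(x)\to0$ by dominated convergence. Since $\E|Z(x)-f(x)|\leq V(x)$, we get (2).

Suppose that $Z(e)=t$ almost surely. Given $x$, choose $m$ with $\P(X_m=x)>0$. Conditionally on $X_m=x$, the variable $Z(e)$ has the unconditional distribution of $Z(x)$. Thus $Z(x)=t$ almost surely for all $x$, and (2) shows that $f$ tends to $t$ at infinity. For $\delta>0$ let $h_\delta=\max(-\delta,\min(\delta,f-t))$. The function $f-t-h_\delta$ is finitely supported. As $|\nabla h_\delta|\leq\min(|\nabla f|,2\delta)$, we have $\|\nabla h_\delta\|_p\to0$ when $\delta\to0$. So the class of $f$ is zero.
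\end{proof}

Two examples show the limits of Theorem~\ref{main}.

\begin{ex}
The group $F_2\times\Z/2\Z$ has infinitely many ends, so its first reduced $\ell^p$-cohomology is non-zero. Its central involution $c$ gives the mixed identity $[c,x_1]$. One therefore has to divide by $K$. The value $p=1$ has to be excluded as well, because $\Z$ has non-zero first reduced $\ell^1$-cohomology.
\end{ex}

\begin{ex}
Cayley graphs cannot be replaced by Schreier graphs. The metabelian group $\Z/2\Z\wr\Z^3$ acts on $\Z^3\times\Z/2\Z$. The Schreier graph for the standard generators consists, up to loops, of two copies of $\Z^3$ joined by one edge. Both copies are transient, so this graph carries a non-constant harmonic function of finite energy.
\end{ex}

\section{Proof of main Theorem~\ref{main}}

In this section $G$ is finitely generated and $f\in D_p(G)$ is a function with non-zero class in $\Hp(G)$. By Theorem~\ref{known}, $G$ is not virtually nilpotent. We first study the action of $G$ on the limits of $f$. We then prove the ping-pong lemma, and finally check its hypotheses for random elements.

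Regard the limit $Z$ of Lemma~\ref{conv} as a random element of $\R^G$, and let $\nu$ be its distribution. The group acts on $\R^G$ by $(g\xi)(x)=\xi(xg)$. For each $m$ we have $Z=X_mZ'$, where $Z'(x)=\lim_nf(xX_m^{-1}X_n)$ has distribution $\nu$ and is independent of $X_1,\dots,X_m$. Hence, for Borel sets $B$,
\begin{equation}\label{markov}
\P(Z\in B\mid X_1,\dots,X_m)=\nu(X_m^{-1}B).
\end{equation}
Taking expectations, we see that $\nu$ is $\mu$-stationary and that $G$ preserves the $\nu$-null sets. Put
$$\Fix(g)=\{\xi\in\R^G:g\xi=\xi\},\qquad K=\{g\in G:\nu(\Fix(g))=1\}.$$
Then $K$ is a normal subgroup of $G$.

\begin{lem}\label{free}
The subgroup $K$ is finite and contains every finite normal subgroup of $G$. For $g\notin K$ we have $\nu(\Fix(g))=0$. The measure $\nu$ has no atoms.
\end{lem}

\begin{proof}
Since $Z(e)$ is not constant, there is $\beta>0$ such that $\E\min(1,|Z(e)-t|)\geq2\beta$ for all $t\in\R$. Indeed, by the triangle inequality one can take $4\beta=\E\min(1,|Z(e)-\widetilde Z(e)|)$, where $\widetilde Z$ is an independent copy of $Z$. If $Z\in\Fix(g)$ then $Z(e)=Z(g)$. Taking $t=f(g)$, we obtain
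$$2\beta\leq1-\nu(\Fix(g))+\E|Z(g)-f(g)|.$$
By Lemma~\ref{conv}(2), the set $\Phi=\{g:\nu(\Fix(g))\geq1-\beta\}$ is therefore finite. It contains $K$.

Let $N$ be a finite normal subgroup and let $g\in N$. Then $xgX_n=xX_ng_n$ with $g_n=X_n^{-1}gX_n\in N$. The walk is transient, so Lemma~\ref{count} gives $f(xgX_n)-f(xX_n)\to0$ almost surely, for every $x$. Thus $gZ=Z$ almost surely, and $g\in K$.

Now suppose that $\nu(\Fix(g))>0$. By (\ref{markov}) and L\'evy's zero-one law,
$$\nu(\Fix(X_m^{-1}gX_m))=\nu(X_m^{-1}\Fix(g))\longrightarrow1$$
almost surely on the event $Z\in\Fix(g)$. So there is a sequence of conjugates $g_m$ of $g$ with $\nu(\Fix(g_m))\to1$. It eventually lies in the finite set $\Phi$, so one of its terms is in $K$. Hence $g\in K$.

Finally, suppose that $\nu$ has atoms. Those of maximal mass form a finite set, which is $G$-invariant by stationarity. The stabiliser of such an atom has finite index, so it is infinite. By the previous paragraph it is contained in $K$, a contradiction.
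\end{proof}

The ping-pong lemma involves no randomness. Let $\Sigma$ be a finite symmetric generating set, and in the lemma take gradients and lengths with respect to $\Sigma$. Let $F$ be a function from $G$ to a normed space with $A=\|\nabla F\|_p<\infty$. Given a finite set $C\subset G$, a number $\varepsilon>0$ and an integer $T\geq1$, define two exceptional sets:
\begin{align*}
D&=C\cup\{x\in G:|\nabla F|(x)>\varepsilon/T\},\\
Y&=\{z\in G:\|F(z^{-1}y)-F(z^{-1})\|>\varepsilon\mbox{ for some }y\in D\mbox{ with }|y|\leq T\}.
\end{align*}
Markov's inequality and Lemma~\ref{count} give
\begin{equation}\label{sizes}
|D|\leq|C|+(AT/\varepsilon)^p,\qquad|Y|\leq|D|\,(AT/\varepsilon)^p.
\end{equation}

\begin{lem}[Ping-pong up to length $T$]\label{pingpong}
Let $1\leq\ell\leq N$ and $m\geq1$ be integers with $mN\leq T$. Let $\gamma_0,\dots,\gamma_{mN}$ be elements of $G$ with $\gamma_r^{-1}\gamma_{r+1}\in\Sigma$ for all $r$. Write $\gamma(t,j)=\gamma_t^{-1}\gamma_j$ for $0\leq t,j\leq mN$, and call the times $0,N,\dots,mN$ \emph{marks}. Assume that
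\begin{itemize}
\item[(a)] $\|F(\gamma(t,t-\ell))-F(\gamma(t,t+\ell))\|>3\varepsilon$ for every mark $t$ with $0<t<mN$;
\item[(b)] $\gamma(t,t')\notin Y$ whenever $t$ and $t'$ are marks with $|t-t'|=N$;
\item[(c)] $\gamma(t,j)\notin D$ whenever $t$ is a mark and $\ell\leq|j-t|<N+\ell$.
\end{itemize}
Then $\gamma(t,j)\notin D$ whenever $t$ is a mark and $|j-t|\geq\ell$. In particular $\gamma_0^{-1}\gamma_{mN}\notin C$.
\end{lem}

\begin{proof}
Suppose not. Choose a mark $u$ and a time $j$ with $|j-u|\geq\ell$ and $y=\gamma(u,j)\in D$, such that $|j-u|$ is as small as possible. The hypotheses are unchanged when the path is reversed, so we may assume that $j>u$. By (c) we have $j\geq u+N+\ell$. Hence $t=u+N$ is a mark with $0<t<mN$.

Every $r\in[u,j]$ satisfies $|r-t|<j-u$. By minimality, $\gamma(t,r)\notin D$ for all $r\in[u,t-\ell]\cup[t+\ell,j]$. A step from a point outside $D$ changes $F$ by at most $\varepsilon/T$, and there are at most $T$ steps. Therefore
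$$\|F(\gamma(t,u))-F(\gamma(t,t-\ell))\|\leq\varepsilon\quad\mbox{and}\quad\|F(\gamma(t,j))-F(\gamma(t,t+\ell))\|\leq\varepsilon.$$
Together with (a), this yields $\|F(\gamma(t,j))-F(\gamma(t,u))\|>\varepsilon$.

Put $z=\gamma(u,t)$. Then $\gamma(t,j)=z^{-1}y$ and $\gamma(t,u)=z^{-1}$. As $y\in D$ and $|y|\leq T$, we conclude that $z\in Y$. This contradicts (b).
\end{proof}

We call $x_1^{\pm1},\dots,x_k^{\pm1}$ \textit{letters}, and write $\bar a$ for the letter inverse to $a$. A \textit{reduced word of length $m\geq1$ with constants in $C$} is an expression
$$w=c_1a_1c_2a_2\dots c_ma_m,$$
where the $a_i$ are letters, the $c_i$ are in $C$, and $c_{i+1}\notin K$ whenever $a_{i+1}=\bar a_i$.

\begin{propo}\label{quant}
Let $C\subset G$ be finite and let $k\geq1$. Let $M_n$ be positive integers such that
\begin{equation}\label{range}
(nM_n)^{2p}\,\rho_{\lfloor n/4\rfloor}\longrightarrow0.
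\end{equation}
Then, with probability tending to $1$, we have $w(X^1_n,\dots,X^k_n)\notin C$ simultaneously for all reduced words $w$ of length at most $M_n$ with constants in $C$.
\end{propo}

\begin{proof}
Enlarging $C$, we may assume that it is symmetric and contains $e$. Put $\Sigma=S\cup C$. Fix $\eta>0$. We will show that the conclusion fails with probability at most $\eta+o(1)$.

We begin by choosing $F$ and $\varepsilon$. For each of the $2k$ letters $a$, take an independent simple random walk $(W^a_r)_{r\geq0}$, and let $Z_a\in\R^G$ be its limit from Lemma~\ref{conv}. Say that a triple $(a,c,b)$, made of two letters $a,b$ and of $c\in C$, is \textit{admissible} if $a\neq b$ or $c\notin K$. For every admissible triple, $Z_a\neq cZ_b$ almost surely. This follows from Lemma~\ref{free}: if $a\neq b$ we use that $\nu$ has no atoms, and if $a=b$ we use that $\nu(\Fix(c))=0$. There are finitely many triples. So we can find a finite set $Q\subset G$ and $\varepsilon>0$ such that, with probability at least $1-\eta$,
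\begin{equation}\label{separate}
\max_{x\in Q}|Z_a(x)-(cZ_b)(x)|>3\varepsilon\quad\mbox{for all admissible }(a,c,b).
\end{equation}
Define $F:G\to\R^Q$ by $F(y)=(f(xy))_{x\in Q}$, and give $\R^Q$ the maximum norm. The coordinates of $F$ are left translates of $f$, so the gradient of $F$ with respect to $\Sigma$ is $p$-summable. For every $c\in C$, the vector $F(cW^a_r)$ converges almost surely to the restriction of $cZ_a$ to $Q$.

Now let $n\geq24$, and set
$$\ell=\lfloor n/3\rfloor,\qquad N=n+1,\qquad T=M_nN.$$
Let $D$ and $Y$ be the exceptional sets given by $\Sigma,F,C,\varepsilon,T$. They are not random. By (\ref{sizes}), $|D|=O(T^p)$ and $|Y|=O(T^{2p})$. Here and below, the implied constants do not depend on $n$.

To each letter $a$ we attach a path $a(0),\dots,a(n)$ in $G$ by
$$x_i(r)=X^i_r,\qquad\bar x_i(r)=(X^i_n)^{-1}X^i_{n-r}.$$
Since $\mu$ is symmetric, each of these paths is a simple random walk. For every letter $a$ we have $\bar a(r)=a(n)^{-1}a(n-r)$. Consider the following three events, in which $a,b$ range over the letters and $c,c'$ over $C$.
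\begin{itemize}
\item[$E_1$:] $\|F(a(\ell))-F(c\,b(\ell-1))\|>3\varepsilon$ for all admissible $(a,c,b)$.
\item[$E_2$:] None of the elements $c\,a(n)$ belongs to $Y\cup Y^{-1}$.
\item[$E_3$:] None of the elements $c\,a(r)$ with $\ell-1\leq r\leq n$, and none of the elements $c\,a(n)\,c'\,b(u)$ with $0\leq u\leq\ell$, belongs to $D$.
\end{itemize}

The first $\ell$ and the last $\ell$ increments of $X^i_n$ do not overlap. Hence the $2k$ paths $(a(r))_{r\leq\ell}$ have the same joint distribution as the paths $(W^a_r)_{r\leq\ell}$. By (\ref{separate}) and Fatou's lemma, $\liminf_n\P(E_1)\geq1-\eta$.

The event $E_2$ fails with probability $O(|Y|\rho_n)$.

The event $E_3$ concerns $O(n)$ random elements. We claim that each of them takes any given value with probability at most $\rho_{\ell-1}$. For $c\,a(r)$ this is clear. For $c\,a(n)\,c'\,b(u)$, let $X^i$ be the walk that defines $a$, and consider its increments with indices $\ell+1,\dots,n-\ell$. They do not occur in $b(u)$, which involves only the first $\ell$ or the last $\ell$ increments of one of the walks. In $a(n)$ they occur once, as a block of $n-2\ell\geq\ell$ consecutive steps. Conditioning on all the other increments proves the claim. So $E_3$ fails with probability $O(n|D|\rho_{\ell-1})$.

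We have $n\leq T$ and $\ell-1\geq\lfloor n/4\rfloor$. The probability that $E_2$ or $E_3$ fails is thus $O(T^{2p}\rho_{\lfloor n/4\rfloor})$, which tends to $0$ by (\ref{range}).

It remains to prove the conclusion on $E_1\cap E_2\cap E_3$. Let $w=c_1a_1\dots c_ma_m$ be reduced, with $m\leq M_n$. Define a path by $\gamma_0=e$ and
$$\gamma_{(i-1)N+1+r}=\gamma_{(i-1)N}\,c_i\,a_i(r)\qquad(1\leq i\leq m,\ 0\leq r\leq n).$$
Its steps are in $\Sigma$, and it ends at $\gamma_{mN}=w(X^1_n,\dots,X^k_n)$. Let $t=iN$ be a mark. For $0\leq r\leq n$ and $0\leq u\leq\ell$ we have, whenever the times lie in $[0,mN]$,
\begin{align*}
\gamma(t,t+1+r)&=c_{i+1}\,a_{i+1}(r),&\gamma(t,t+N+1+u)&=c_{i+1}\,a_{i+1}(n)\,c_{i+2}\,a_{i+2}(u),\\
\gamma(t,t-r)&=\bar a_i(r),&\gamma(t,t-N-u)&=\bar a_i(n)\,c_i^{-1}\,\bar a_{i-1}(u).
\end{align*}
In the last formula, if $i=1$ then $u=0$ and the final factor is $e$.

Since $w$ is reduced, the triple $(\bar a_i,c_{i+1},a_{i+1})$ is admissible for $0<i<m$. So $E_1$ gives hypothesis (a) of Lemma~\ref{pingpong}. The event $E_2$ gives (b), and $E_3$ gives (c). The lemma shows that $\gamma_{mN}\notin C$.
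\end{proof}

We can now prove Theorem~\ref{main}. By Lemma~\ref{free}, $K$ is the largest finite normal subgroup of $G$. Let $w\in(G/K)\ast F_k$ be non-trivial. If $w\in G/K$, it never takes the trivial value. Otherwise, the normal form in a free product shows that $w$ is the image of $w'c$, where $w'$ is a reduced word of some length $m\geq1$ and $c\in G$. Let $C$ be a finite set containing the constants of $w'$ and the coset $Kc^{-1}$. By Theorem~\ref{known}(2), the constant sequence $M_n=m$ satisfies (\ref{range}). Proposition~\ref{quant} shows that $w'(X^1_n,\dots,X^k_n)\,c\notin K$ with probability tending to $1$. This completes the proof.\qed

\section{Laws and Burnside groups}

We deduce the three corollaries stated in the introduction.

\begin{proof}[Proof of Corollary~\ref{law}]
Assume first that $G$ is finitely generated and has an infinite normal subgroup $N$ satisfying a law $v\in F_k$. Suppose that $\Hp(G)\neq0$, and let $K$ be as in Theorem~\ref{main}. The image of $N$ in $G/K$ contains a non-trivial element $c$. The commutators $[c,x_1],\dots,[c,x_k]$ are part of a free basis of the kernel of $(G/K)\ast F_k\to(G/K)\times F_k$ (see~\cite[Section~I.1.3]{Serre}). Hence
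$$w=v([c,x_1],\dots,[c,x_k])$$
is a non-trivial element of $(G/K)\ast F_k$. Any substitution of elements of $G/K$ sends these commutators into the image of $N$, which satisfies $v$. So $w$ is a mixed identity of $G/K$, contradicting Theorem~\ref{main}.

Taking $N=G$, we obtain the result for infinite finitely generated groups satisfying a law. For finite groups it is trivial.

Now let $G$ be a countable group satisfying a law, and let $b:G\to\ell^p(G)$ be a cocycle. Fix a finite set $E\subset G$ and $\delta>0$, and let $H$ be the subgroup generated by $E$. As an $H$-module, $\ell^p(G)$ is an $\ell^p$-sum of copies of $\ell^p(H)$, and the components of $b|_H$ are cocycles. Discarding all but finitely many components, we can change each $b(g)$, $g\in E$, by less than $\delta$ in norm. Each remaining component is a limit of coboundaries, because $H$ is finitely generated and satisfies a law. So $b$ is within $2\delta$ of a coboundary on $E$. Thus $\Hp(G)=0$.
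\end{proof}

\begin{proof}[Proof of Corollary~\ref{burnside}]
A group of exponent $q$ satisfies the law $x_1^q$, so Corollary~\ref{law} applies. The statement on $p$-harmonic functions follows from the description of $\Hp(G)$ recalled after Definition~\ref{coh}. By Benjamini, Lyons, Peres and Schramm~\cite{BLPS}, the free and wired uniform spanning forests of a connected locally finite graph coincide exactly when all harmonic functions of finite energy on it are constant. This is the case $p=2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{girth}]
A group with $\betti(G)>0$ is non-amenable by~\cite{CG}, and has $\overline{H}{}^1_2(G)\neq0$. Let $\rho<1$ be given by Theorem~\ref{known}(3), and choose
$$0<c<\frac{\log(1/\rho)}{8p}.$$
Then $M_n=\lfloor e^{cn}\rfloor$ satisfies (\ref{range}). For $C=\{e\}$, the reduced words with constants in $C$ are exactly the non-trivial reduced words of $F_k$. Proposition~\ref{quant} gives the first statement. The second follows by taking $k=1$, since $|X^1_n|\leq n$.
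\end{proof}

\begin{thebibliography}{99}

\bibitem{ALP}
Alano Ancona, Russell Lyons, and Yuval Peres.
\newblock Crossing estimates and convergence of Dirichlet functions along random walk and diffusion paths.
\newblock {\em Annals of Probability}, 27:970--989, 1999.

\bibitem{BV}
Mohammed E.~B. Bekka and Alain Valette.
\newblock Group cohomology, harmonic functions and the first $L^2$-Betti number.
\newblock {\em Potential Analysis}, 6:313--326, 1997.

\bibitem{BLPS}
Itai Benjamini, Russell Lyons, Yuval Peres, and Oded Schramm.
\newblock Uniform spanning forests.
\newblock {\em Annals of Probability}, 29:1--65, 2001.

\bibitem{CG}
Jeff Cheeger and Mikhael Gromov.
\newblock $L_2$-cohomology and group cohomology.
\newblock {\em Topology}, 25:189--215, 1986.

\bibitem{vdDW}
Lou van den Dries and Alex~J. Wilkie.
\newblock Gromov's theorem on groups of polynomial growth and elementary logic.
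\newblock {\em Journal of Algebra}, 89:349--374, 1984.

\bibitem{DS}
Cornelia Dru\c{t}u and Mark Sapir.
\newblock Tree-graded spaces and asymptotic cones of groups.
\newblock {\em Topology}, 44:959--1058, 2005.

\bibitem{FK}
Carsten Feldkamp and Steffen Kionke.
\newblock On upper bounds for the first $\ell^2$-Betti number.
\newblock arXiv preprint, 2022.

\bibitem{Gou15}
Antoine Gournay.
\newblock Boundary values, random walks and $\ell^p$-cohomology in degree one.
\newblock {\em Groups, Geometry, and Dynamics}, 9, 2015. arXiv:1303.4091.

\bibitem{Gou16}
Antoine Gournay.
\newblock Mixing, malnormal subgroups and cohomology in degree one.
\newblock arXiv:1607.05056, 2016.

\bibitem{Gro81}
Mikhael Gromov.
\newblock Groups of polynomial growth and expanding maps.
\newblock {\em Publications Math\'ematiques de l'IH\'ES}, 53:53--78, 1981.

\bibitem{Gro93}
Mikhael Gromov.
\newblock Asymptotic invariants of infinite groups.
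\newblock In {\em Geometric Group Theory, Vol.~2}, London Mathematical Society Lecture Note Series 182. Cambridge University Press, 1993.

\bibitem{HO}
Michael Hull and Denis Osin.
\newblock Transitivity degrees of countable groups and acylindrical hyperbolicity.
\newblock {\em Israel Journal of Mathematics}, 216:307--353, 2016.

\bibitem{Kesten}
Harry Kesten.
\newblock Full Banach mean values on countable groups.
\newblock {\em Mathematica Scandinavica}, 7:146--156, 1959.

\bibitem{MS}
Joseph Maher and Alessandro Sisto.
\newblock Random subgroups of acylindrically hyperbolic groups and random covering results.
\newblock {\em International Mathematics Research Notices}, 2019.

\bibitem{MV}
Florian Martin and Alain Valette.
\newblock On the first $L^p$-cohomology of discrete groups.
\newblock {\em Groups, Geometry, and Dynamics}, 1:81--100, 2007.

\bibitem{Osin}
Denis Osin.
\newblock $L^2$-Betti numbers and non-unitarizable groups without free subgroups.
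\newblock {\em International Mathematics Research Notices}, 2009(22):4220--4231, 2009.

\bibitem{OTY}
D.~Osin, K.~Toyosawa, and Z.~Yang.
\newblock A paradoxical route from hyperbolic geometry to proper proximality.
\newblock arXiv:2609.21896, 2026.

\bibitem{PT}
Jesse Peterson and Andreas Thom.
\newblock Group cocycles and the ring of affiliated operators.
\newblock {\em Inventiones Mathematicae}, 185:561--592, 2011.

\bibitem{Serre}
Jean-Pierre Serre.
\newblock {\em Trees}.
\newblock Springer, 1980.

\bibitem{St}
Bogdan Stankov.
\newblock Convergence towards the end space for random walks on Schreier graphs.
\newblock arXiv preprint, 2019.

\bibitem{Tes}
Romain Tessera.
\newblock Vanishing of the first reduced cohomology with values in an $L^p$-representation.
\newblock {\em Annales de l'Institut Fourier}, 59:851--876, 2009.

\bibitem{Woess}
Wolfgang Woess.
\newblock {\em Random Walks on Infinite Graphs and Groups}.
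\newblock Cambridge Tracts in Mathematics 138. Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
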